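\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{applemma}{Lemma}
\renewcommand{\theapplemma}{A.\arabic{applemma}}

\def\CC{{\mathbb C}} \def\RR{{\mathbb R}} \def\HH{{\mathbb H}}
\def\Q{{\mathcal Q}} \def\T{{\mathcal T}} \def\P{{\mathcal P}}
\def\F{{\mathcal F}} \def\A{{\mathcal A}} \def\K{{\mathcal K}}
\def\R{{\mathcal R}} \def\X{{\mathcal X}} \def\ML{{\mathcal{ML}}}
\def\dd{\partial} \def\s{\sigma} \def\a{\alpha} \def\b{\beta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}
\def\Re{\operatorname{Re}} \def\Im{\operatorname{Im}}

\begin{document}

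\begin{center}
{\LARGE Lengths are coordinates\\[2mm] for arbitrary bending laminations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Choi and Series proved that a geometrically finite hyperbolic $3$-manifold
whose convex core is bent along given closed curves is determined by the
lengths of those curves. We extend their theorem to every geodesic lamination.
Injectivity comes from a strict inequality between volumes and lengths which
holds for any two structures, even if their bending laminations cross and their
cusps differ. The inequality also proves Thurston's conjecture on the induced
metric of the convex core boundary in the presence of rank-$1$ cusps.

\medskip
\noindent{\it Key words: convex core, bending lamination, dual volume}
\end{abstract}

\section{Introduction}

We study how far lengths measured on the boundary of the convex core determine
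a hyperbolic $3$-manifold. Choi and Series~\cite{CS} showed that they are
coordinates for the structures bent along a fixed system of closed curves. We
remove first the assumption that the bending lines are closed, and then the
assumption that the structures being compared have the same bending lines.

Throughout, $\bar N$ is a compact oriented $3$-manifold with hyperbolizable
interior $N$, whose boundary is non-empty and consists of surfaces of genus at
least $2$. Thus, as in~\cite{CS}, there are no rank-$2$ cusps. The boundary may
be compressible. Let $\s$ be a geometrically finite structure on $N$, taken up
to isotopy, with convex core $C(\s)$ of volume $V(\s)$. We call $\s$ a
{\it convex structure} if $V(\s)>0$, and {\it Fuchsian} otherwise. The rank-$1$
cusps define a curve system $P=P(\s)$ on $\dd\bar N$, the {\it parabolic
locus}, and $\dd C(\s)$ defines a finite area hyperbolic metric $m(\s)$ on
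$\dd\bar N-P$. The {\it bending lamination} $\b(\s)$ is the bending measure of
$\dd C(\s)$ together with weight $\pi$ on each curve of $P$. For a measured
lamination $\mu$ on $\dd\bar N$, let $l_\mu(\s)$ be its length in $m(\s)$.
Curves of $P$ have length $0$, and $l_\mu(\s)=\infty$ if $\mu$ crosses $P$.

In the following theorem, the image was found by Bonahon--Otal~\cite{BO} and
Lecuire~\cite{Le}. Injectivity is due to~\cite{BO} for closed curves, to
Dular--Schlenker~\cite{DS1} in the absence of cusps, and to Dular~\cite{D} in
general. The last sentence is a special case of~\cite[Theorem B]{D}.

\begin{thm}[Bending parameterization]\label{thm:bend}
The map $\s\mapsto\b(\s)$ is a bijection from the convex structures to the
measured laminations $\b$ such that:

(a) no closed leaf has weight greater than $\pi$;

(b) $i(\b,\dd A)$ is bounded away from $0$ over all essential annuli $A$;

(c) $i(\b,\dd\Delta)>2\pi$ for every essential disk $\Delta$.

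\noindent If $\b(\s_k)\to\b(\s)$ through measures carried by one lamination,
then $\s_k\to\s$ strongly.
\end{thm}

Let $\lambda$ be any geodesic lamination on $\dd\bar N$. Up to scale it carries
finitely many ergodic transverse measures $\mu_1,\dots,\mu_n$, and each
transverse measure is a unique non-negative combination of these. Let
$\P(N,\lambda)$ be the set of convex structures whose bending lamination is
carried by $\lambda$, and write $\b(\s)=\sum\theta_j(\s)\mu_j$. A {\it stratum}
of $\P(N,\lambda)$ is the subset with a given parabolic locus $P$. On a stratum
we discard the coordinates belonging to $P$, which are constant.

\begin{introthm}[Length and mixed parameterization]\label{thm:A}
For every $\lambda$, every ordering of the $\mu_j$ and every $0\le p\le n$, the
map
$$\s\mapsto\big(l_{\mu_1}(\s),\dots,l_{\mu_p}(\s),
\theta_{p+1}(\s),\dots,\theta_n(\s)\big)$$
is injective on $\P(N,\lambda)$. On each stratum it is a real-analytic
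diffeomorphism onto its image.
\end{introthm}

Theorems A and B of~\cite{CS} treat the case in which all the $\mu_j$ are
closed curves. The injectivity is a consequence of our main result, in which no
lamination is fixed.

\begin{introthm}[Comparison]\label{thm:B}
Let $\s\ne\s'$ be any two convex structures on $N$, with bending laminations
$\b,\b'$. Then
\begin{equation}\label{eq:main}
V(\s')-V(\s)<\tfrac12\big(l_{\b'}(\s)-l_\b(\s)\big).
\end{equation}
Consequently
\begin{equation}\label{eq:mono}
l_\b(\s)+l_{\b'}(\s')<l_{\b'}(\s)+l_\b(\s').
\end{equation}
\end{introthm}

In particular, any two convex structures are told apart by the length of one of
their two bending laminations.

Let $\Q_P$ be the space of all geometrically finite structures with parabolic
locus $P$, assumed non-empty, and let $\T_P$ be the Teichm\"uller space of
$\dd\bar N-P$. Thurston conjectured that $m(\s)$ determines $\s$. For
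$P=\emptyset$ this was recently proved by Dular and Schlenker~\cite{DS2}.

\begin{introthm}[Metric parameterization]\label{thm:C}
For every $P$, the map $m:\Q_P\to\T_P$ is a homeomorphism, and a $C^1$
diffeomorphism away from the Fuchsian structures. Moreover, two convex
structures in $\Q_P$ coincide provided that on each component of $\dd\bar N-P$
they have either the same metric or the same bending measure.
\end{introthm}

These results rest on a local estimate. Let $\varpi$ be the Weil--Petersson
form on $\T_P$, normalized as in Section~\ref{sec:def}. For a tangent vector
$z$ to the complex manifold $\Q_P$, let $\|z\|$ be the infimum of the $L^2$
norms, over the convex core, of the $\mathfrak{sl}(2,\CC)$-valued $1$-forms
representing $z$.

\begin{introthm}[Positivity]\label{thm:D}
If $z\neq0$ is tangent to $\Q_P$ at a convex structure, then
$$\varpi\big(dm(iz),dm(z)\big)\ \ge\ \|z\|^2>0 .$$
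\end{introthm}

\noindent{\bf Remark.} We do not describe the image of the map in
Theorem~\ref{thm:A}. Nor do we discuss its differentiability across strata,
which for closed curves is treated in~\cite{CS}.

\medskip

For once-punctured torus groups, lengths of irrational bending laminations were
used as coordinates by Keen and Series~\cite{KeS}, see also~\cite{Se}. The
quantity $V^*=V-\frac12l_\b$ is the {\it dual volume} of Krasnov and
Schlenker~\cite{KrS}. When $\b'=0$ and there are no cusps, the non-strict form
of (\ref{eq:main}) follows from Mazzoli's work~\cite{Ma2} on the infimum of
$V^*$. For quasifuchsian groups, Mesbah~\cite{Me} prescribed the metric on one
side and the bending on the other, and proved uniqueness for small bending.

The closest work is~\cite{DS2}. There, an integration by parts on smooth convex
domains approximating the core gives a lower bound for a Hessian of the dual
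volume. That bound has an error term, and constants which depend on a compact
set of convex cocompact structures. We too integrate by parts on such domains,
but we work with the bundle-valued forms of Hodgson and Kerckhoff~\cite{HK}, a
possibility mentioned in~\cite{DS2}, and we normalize the deformation
differently. Our boundary condition is one of the self-adjoint conditions for
the curl operator studied by Hiptmair, Kotiuga and Tordeux~\cite{HKT}. The
resulting estimate has constant $1$ and no error term, so it survives when
cusps form. The case $P=\emptyset$ of the homeomorphism in Theorem~\ref{thm:C}
is quoted from~\cite{DS2} and used in the proof of Theorem~\ref{thm:B}.

To prove Theorem~\ref{thm:B}, we first take $\b'$ supported on a pants
decomposition and minimize $2V^*+l_{\b'}$ over the metrics in which the pants
curves have bounded length. The main difficulty is to show that a minimum
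exists. It is then bent along the same pants decomposition, and we can apply
the concavity of volume discovered in~\cite{CS}. Approximation gives the
non-strict inequality in general, and Theorem~\ref{thm:D} rules out equality.

\medskip

Sections~\ref{sec:convex} and~\ref{sec:def} collect background.
Theorem~\ref{thm:D} is proved in Section~\ref{sec:pos}, and its local
consequences are drawn in Section~\ref{sec:local}. Section~\ref{sec:comp}
proves Theorem~\ref{thm:B}, using two lemmas about surfaces from the Appendix.
Theorems~\ref{thm:A} and~\ref{thm:C} are deduced in Section~\ref{sec:global}.

\section{Convex structures}\label{sec:convex}

\subsection{The boundary of the core}

The conformal boundary identifies $\Q_P$ with a Teichm\"uller space. Its
complex dimension $d$ is the number of curves in a pants decomposition of
$\dd\bar N-P$. Holonomy identifies $\Q_P$ locally with the part of the
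character variety $\R(N)$ on which $P$ is parabolic. Let $\ML_P$ be the space
of compactly supported measured laminations on $\dd\bar N-P$. It is a manifold
of real dimension $2d$.

For Fuchsian $\s$, we take $\dd C(\s)$ to be the two sides of the totally
geodesic surface $C(\s)$, joined along its boundary geodesics with bending
angle $\pi$. With this convention $V$, $m$ and $\b-\pi P\in\ML_P$ are
continuous on $\Q_P$. The conformal boundary, and hence $\s$, is recovered
continuously from $(m,\b)$ by grafting; see~\cite{Bo2,KT}.

The Fuchsian structures form a closed set $\F\subset\Q_P$. If $d>0$ it is
nowhere dense, since the traces of all squares are real on it. Each metric in
$m(\F)$ has an orientation reversing isometric involution, which exchanges the
two sides and determines $\b$. Hence $m|_\F$ is finite-to-one, and $m(\F)$ lies
in a countable union of submanifolds of real codimension $d$.

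\begin{thm}[Bridgeman--Canary~\cite{BC}]\label{thm:BC}
The length $l_{\b(\s)}(\s)$ is bounded above in terms of $\chi(\dd\bar N)$ and
a positive lower bound for the lengths of the closed geodesics of $m(\s)$ which
are null-homotopic in $N$.
\end{thm}

Thus if $m(\s)$ stays in a compact set, so do $\b(\s)$ and the conformal
boundary. In other words, $m:\Q_P\to\T_P$ is proper.

\subsection{Polyhedral structures}\label{sec:poly}

Call a convex structure $\s$ {\it polyhedral} if the support of $\b(\s)$ is a
pants decomposition $\a=\{\a_j\}$ of $\dd\bar N$. By~\cite[Theorem C]{CS}, the
traces of the curves in $P$ and the complex lengths $L_j$ of the other $\a_j$
are then holomorphic coordinates on $\R(N)$ near $\s$.

For $\a_j\not\subset P$ we also have the complex Fenchel--Nielsen twist $T_j$.
This is the complex distance, along the axis of $\a_j$, between the common
perpendiculars to chosen boundary axes of the two adjacent pairs of pants. The
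common perpendicular for matrices $g,g'$ is the axis of the half-turn $gg'-g'g$,
which still makes sense when $g'$ is parabolic. So $T_j$ is holomorphic near
$\s$ in $\R(N)$. On a surface bent along $\a$ we have $L_j=l_{\a_j}$ and, up to
a constant, $T_j=\tau_j+i\theta_j$, where $\tau_j$ is the real twist. We use
this formula to fix the direction of twists and earthquakes.

\begin{lemma}\label{lem:approx}
(i) The map $\s\mapsto\b(\s)-\pi P$ is an open embedding of $\Q_P-\F$ in
$\ML_P$. Polyhedral structures are dense in $\Q_P-\F$.

(ii) Let $\s\in\Q_P$ be polyhedral. For small $\epsilon>0$ there is a
polyhedral structure $\s^\epsilon$ without cusps whose bending lamination is
$\b(\s)-\epsilon P$. As $\epsilon\to0$, we have $\s^\epsilon\to\s$ strongly,
$V(\s^\epsilon)\to V(\s)$, and $l_\mu(\s^\epsilon)\to l_\mu(\s)$ whenever
$i(\mu,P)=0$.
\end{lemma}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:bend}, invariance of domain, and the
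density of positively weighted pants decompositions in $\ML_P$.

In (ii), the numbers $i(\b(\s),\dd\Delta)$ lie in a closed discrete set, so
their infimum exceeds $2\pi$. Hence $\b(\s)-\epsilon P$ satisfies (a)--(c) for
small $\epsilon$, and Theorem~\ref{thm:bend} gives $\s^\epsilon$ and its strong
convergence. Volumes of convex cores converge under strong convergence to a
geometrically finite limit~\cite{Ta}. Finally, all the $l_{\a_j}$ converge, as
do the twists $\tau_j=\Re T_j$ for $\a_j\not\subset P$. If $i(\mu,P)=0$, then
$l_\mu$ is a continuous function of these parameters.
\end{proof}

\section{Deformation spaces}\label{sec:def}

\subsection{Variation of the boundary}

For $\mu\in\ML_P$, the function $l_\mu$ is real-analytic on $\T_P$ and its
differential depends continuously on $\mu$. At each point of $\T_P$,
\begin{equation}\label{eq:inj}
dl_\mu=dl_\nu\quad\Longrightarrow\quad\mu=\nu ,
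\end{equation}
see~\cite{Ke} and~\cite[\S5]{Th2}. Let $e_\mu$ be the infinitesimal earthquake
along $\mu$. By Wolpert's formulae~\cite{Wo}, we can scale the Weil--Petersson
form by a non-zero real constant so that
\begin{equation}\label{eq:wolpert}
\varpi(e_\mu,\cdot)=dl_\mu,\qquad \varpi=\sum_j d\tau_j\wedge dl_{\a_j}.
\end{equation}

Let $\X_P$ be the product, over the components of $\dd\bar N-P$, of the
$PSL(2,\CC)$ character varieties with parabolic punctures. Let
$r:\Q_P\to\X_P$ be restriction, a holomorphic map into the smooth part. Write
$\hol(m,\mu)\in\X_P$ for the holonomy of the metric $m$ bent along $\mu$, so
that $r(\s)=\hol(m(\s),\b(\s)-\pi P)$.

\begin{thm}[Bonahon]\label{thm:bon}
Let $\s\in\Q_P-\F$. Suppose that $\b(\s)-\pi P$ is carried by a compact
lamination in $\dd\bar N-P$ with ergodic measures $\mu_j$.

(i) Near the values given by $\s$, the map
$(m,\theta)\mapsto\hol(m,\sum\theta_j\mu_j)$ is real-analytic, negative
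$\theta_j$ being allowed. Let $B$ be its derivative in $m$ at $\s$. Every
tangent vector to $\X_P$ at $r(\s)$ is uniquely of the form $Bv+iBw$, and the
derivative in $\theta_j$ is $iBe_{\mu_j}$.

(ii) The map $m:\Q_P\to\T_P$ is $C^1$. If $dr(z)=Bv+iBw$, then $dm(z)=v$.

(iii) Along a $C^1$ path $\s_t$ in $\Q_P$ starting at $\s$, the right
derivatives at $0$ of $V(\s_t)$ and of $\frac12l_{\b(\s_t)}(\s)$ exist and are
equal.
\end{thm}

Part (i) expresses the fact that the shear-bend coordinates~\cite{Bo1} of a
maximal lamination containing the $\mu_j$ are holomorphic, with the metric as
real part and the bending as imaginary part. Part (ii) is proved in~\cite{Bo2};
see also~\cite[Theorem 4.6]{Ma1} for the formula. Part (iii) is the Schl\"afli
formula~\cite{Bo3}.

The right derivative of $l_{\b(\s_t)}(\s_t)$ is that of $l_{\b(\s_t)}(\s)$ plus
$dl_{\b(\s)}(\dot m)$. So, as observed in~\cite{KrS}, $V^*$ is $C^1$ on
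$\Q_P-\F$, with
\begin{equation}\label{eq:dual}
dV^*=-\tfrac12\,dl_{\b(\s)}\circ dm .
\end{equation}

Denote the left side of the inequality in Theorem~\ref{thm:D} by $h(z)$. By
(ii), $h$ is continuous on the tangent bundle of $\Q_P-\F$, and
\begin{equation}\label{eq:h}
h(z)=\varpi(v,w)\qquad\text{when }dr(z)=Bv+iBw .
\end{equation}
At a polyhedral structure we have $dL_j(z)=dl_{\a_j}(v)+i\,dl_{\a_j}(w)$, and
similarly for $T_j$. Thus (\ref{eq:wolpert}) gives
\begin{equation}\label{eq:hFN}
h(z)=\sum_{\a_j\not\subset P}\Im\big(dL_j(z)\,\overline{dT_j(z)}\big).
\end{equation}

\subsection{Deformations as differential forms}

Give $N$ the metric $\s$, with holonomy $\rho$. As in~\cite{HK}, identify the
flat $\mathfrak{sl}(2,\CC)$-bundle with $E=TN\otimes\CC$. With the appropriate
orientation convention, the flat connection is
$$D_Xs=\nabla_Xs+i\,X\times s ,$$
and a parallel section corresponds to the Killing field given by its real part.
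We extend $\times$ and $\langle\ ,\ \rangle$ {\it complex bilinearly}. The form
$\langle\ ,\ \rangle$ is then $D$-parallel. We regard an $E$-valued $1$-form as
a field of endomorphisms of $E$, with the Hilbert--Schmidt norm.

Let $\mathcal H\subset\HH^3$ be the convex hull of the limit set. A closed form
$\omega$ on the interior of $C(\s)$ represents the class of the cocycle
$z=\dot\rho\rho^{-1}$ if it lifts to $df$, where
$f:\operatorname{int}\mathcal H\to\mathfrak{sl}(2,\CC)$ is locally $H^1$ and
$$f(\rho(\gamma)x)=\Ad\rho(\gamma)f(x)+z(\gamma).$$
By definition, $\|z\|^2$ is the infimum of $\int_{C(\s)}|\omega|^2$ over these
forms.

\begin{lemma}\label{lem:lsc}
Suppose that convex structures $\s_k$ converge strongly to a convex structure
$\s$, and that tangent vectors $z_k$ to $\R(N)$ at $\s_k$ converge to $z$. Then
$\|z\|\le\liminf\|z_k\|$. Moreover $\|z\|>0$ if $z\ne0$.
\end{lemma}

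\begin{proof}
Choose convergent representations $\rho_k\to\rho$ and cocycles $z_k\to z$. We
may assume that $\|z_k\|$ has a finite limit. Take $f_k$ as above, within $1/k$
of the infimum. Attracting fixed points converge, so every compact subset of
$\operatorname{int}\mathcal H$ eventually lies in
$\operatorname{int}\mathcal H_k$. By strong convergence it projects to
$C(\s_k)$ with bounded multiplicity. By the Poincar\'e inequality, there are
constants $c_k$ such that a subsequence of $f_k-c_k$ converges weakly in
$H^1_{\rm loc}$ to some $f$.

The cocycles $z_k(\gamma)+\Ad\rho_k(\gamma)c_k-c_k$ then converge to the
cocycle of $f$. As $\rho$ is non-elementary, the $c_k$ converge, so $df$
represents $z$. A compact subset of the interior of a fundamental domain in
$\mathcal H$ eventually embeds in $C(\s_k)$. The inequality therefore follows
from weak lower semicontinuity of the $L^2$ norm. If $\|z\|=0$, the same
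argument for the constant sequence gives a constant $f$, so $z$ is a
coboundary.
\end{proof}

\section{The positivity theorem}\label{sec:pos}

\subsection{Normalization on a convex domain}

Define an indefinite Hermitian form on $E$-valued $1$-forms by
$$q(\omega,\eta)=\tr(\omega\bar\eta)-\tr\omega\,\tr\bar\eta .$$

\begin{lemma}\label{lem:id}
Let $\omega$ be a smooth closed $E$-valued $1$-form.

(i) For every smooth section $s$,
$q(\omega,Ds)=\dv\big(\omega\bar s-(\tr\omega)\bar s\big)$.

(ii) $q(\omega,\omega)\,{\rm vol}=d\Psi$, where
$\Psi(X,Y)=\Im\langle\omega X,\overline{\omega Y}\rangle$.

(iii) If $\omega$ is symmetric, then $\tr\omega=0$, and so
$q(\omega,\omega)=|\omega|^2$.
\end{lemma}

\begin{proof}
That $\omega$ is closed means that
$$d^\nabla\omega(X,Y):=(\nabla_X\omega)Y-(\nabla_Y\omega)X
=-i\,(X\times\omega Y-Y\times\omega X).$$
Let $e_1,e_2,e_3$ be a positive orthonormal frame and let $u=\bar s$. Then
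\begin{align*}
\dv\big(\omega u-(\tr\omega)u\big)
&=\sum_j\langle d^\nabla\omega(e_j,u),e_j\rangle
 +\tr(\omega\nabla u)-\tr\omega\,\dv u\\
&=i\sum_j\langle u\times\omega e_j,e_j\rangle
 +\tr(\omega\nabla u)-\tr\omega\,\dv u .
\end{align*}
Since $\overline{Ds}(X)=\nabla_Xu+i\,u\times X$, this proves (i).

Next, $e_1\times\omega e_2-e_2\times\omega e_1=(\tr\omega-\omega^t)e_3$. Hence
for any endomorphism $\eta$,
$$\sum_{\rm cyclic}\langle d^\nabla\omega(e_1,e_2),\eta e_3\rangle
=i\big(\tr(\omega\eta)-\tr\omega\,\tr\eta\big).$$
For $\eta=\bar\omega$, the imaginary part of the left side is
$d\Psi(e_1,e_2,e_3)$, which gives (ii). For $\eta={\rm id}$, the right side is
$-2i\tr\omega$, and the left side is the exterior derivative of the $2$-form
$\langle\omega X,Y\rangle-\langle\omega Y,X\rangle$. This gives (iii).
\end{proof}

\begin{prop}\label{prop:gauge}
Let $\Omega\subset N$ be a compact domain with smooth convex boundary, and let
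$\omega_0$ be a smooth closed $E$-valued $1$-form on $\Omega$. There is a smooth
section $s$ such that $\omega_0+Ds$ is symmetric,
$\|s\|_{L^2}\le\|\omega_0\|_{L^2}$, and $\int_\Omega q(Ds,Ds)\le0$.
\end{prop}

\begin{proof}
Define $G$ by
$\langle G,X\times Y\rangle=\langle\omega_0X,Y\rangle-\langle\omega_0Y,X\rangle$,
so that $|G|\le\sqrt2\,|\omega_0|$. Since
$\langle D_Xs,Y\rangle-\langle D_Ys,X\rangle
=\langle\curl s-2is,X\times Y\rangle$, we have to solve
\begin{equation}\label{eq:curl}
\curl s-2is=-G .
\end{equation}

Write $s^\top$ for the $1$-form on $\dd\Omega$ dual to the tangential part of
$s$, and $*$ for the Hodge star of $\dd\Omega$. Fix a subspace
$\Lambda\subset H^1(\dd\Omega;\RR)$ which is Lagrangian for the cup product.
Let
$$\mathcal D=\{s\in L^2:\ \curl s\in L^2,\ d{*}s^\top=0,\
[*s^\top]\in\Lambda\otimes\CC\}.$$
We check that $\curl$ is self-adjoint on $\mathcal D$, as in the Euclidean
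case~\cite{HKT}.

If $s$ and $\curl s$ are in $L^2$, then $s^\top$ and $ds^\top$ are in
$H^{-1/2}$, the latter being the normal component of $\curl s$. For
$s\in\mathcal D$, ellipticity of $d+d^*$ on $\dd\Omega$ gives
$s^\top\in H^{1/2}$. So $s$ is the sum of an $H^1$ field and a field with zero
tangential trace. The second summand is a limit, in the graph norm, of
compactly supported fields. Hence Green's formula holds for $s,u\in\mathcal D$:
$$\int_\Omega\langle\curl s,\bar u\rangle-\langle s,\curl\bar u\rangle
=\int_{\dd\Omega}s^\top\wedge\bar u^\top
=\int_{\dd\Omega}*s^\top\wedge*\bar u^\top=0 .$$
Conversely, let $s$ be in the domain of the adjoint. Then $\curl s\in L^2$, and
$\int *s^\top\wedge\zeta=0$ for all smooth closed $\zeta$ with
$[\zeta]\in\Lambda$. Taking $\zeta$ exact shows that $*s^\top$ is closed. Its
class is orthogonal to $\Lambda$, so $s\in\mathcal D$.

It follows that (\ref{eq:curl}) has a solution $s\in\mathcal D$ with
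$\|s\|_{L^2}\le\frac12\|G\|_{L^2}$. Its divergence $\dv s=\dv G/2i$ is smooth.
If $s\in H^k$, then $\curl s\in H^k$, so $ds^\top\in H^{k-1/2}$ and
$s^\top\in H^{k+1/2}$. The standard regularity theorem for divergence and
curl~\cite{Sch} then gives $s\in H^{k+1}$. By induction $s$ is smooth.

On $\dd\Omega$, write $s=Z+fn$ with $n$ the outward normal and $Z$ tangent. Let
$A=\nabla n\ge0$ be the shape operator. By Lemma~\ref{lem:id}(i),
$$\int_\Omega q(Ds,Ds)=\int_{\dd\Omega}\Big(\bar Z(f)-\bar f\dv_{\dd\Omega}Z
+i\langle\bar Z\times Z,n\rangle-\langle AZ,\bar Z\rangle-|f|^2\tr A\Big).$$
The first two terms integrate to zero because $\dv_{\dd\Omega}Z=0$. The third
gives $i\int\bar s^\top\wedge s^\top=0$. The last two are non-positive.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

We begin with a representative of $z$ which is adapted to the faces of the
core.

\begin{lemma}\label{lem:adapted}
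Let $\s$ be polyhedral without cusps, let $C=C(\s)$, and let $z$ be tangent to
$\Q_\emptyset$ at $\s$. Then $z$ is represented by a smooth closed form
$\omega_0$ on $N$ such that:

(i) $\langle\omega_0u-(\tr\omega_0)u,n\rangle=0$ for every vector $u$ based on
a face of $\dd C$ with normal $n$;

(ii) $\int_Cq(\omega_0,\omega_0)=h(z)$.
\end{lemma}

\begin{proof}
Around a bending line $\a_j$ take cylindrical coordinates $(r,\phi,t)$, with
positive orthonormal frame $e_r,e_\phi,e_t$. The section
$K=\cosh r\,e_t+i\sinh r\,e_\phi$ is parallel, and $\langle K,K\rangle=1$. The
Killing fields of $K$ and $iK$ are $\dd_t$ and $-\dd_\phi$. Thus $dt\otimes K$
represents a deformation which increases $\log l_{\a_j}$ at unit rate. The
cohomologous form
$$\xi=dt\otimes K-D(\tanh r\,e_r)$$
is smooth across the axis, and direct calculation gives
$$\xi(e_r)=-e_r/\cosh^2r,\qquad \xi(e_t)=e_t/\cosh^2r .$$
So $\xi$ preserves the tangent spaces of every half-plane bounded by the axis,
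and is given by the same formula on each.

Let $S$ be the surface $\dd\bar N$ with metric $m(\s)$, each component placed
as a totally geodesic surface in its Fuchsian manifold. Tangent vectors $v$ to
$\T_\emptyset$ are cohomology classes with coefficients in the flat subbundle
$TS\oplus i\RR n$. The first cohomology of an annulus around $\a_j$ is spanned
by $\xi$. So we can represent $v$ by a form equal to
$d\log l_{\a_j}(v)\,\xi$ near each $\a_j$. For a real tangent field $Y$, the
normal part of $D_XY$ is $iX\times Y$. Hence there is a unique $Y$, vanishing
near $\a$, such that adding $DY$ removes the normal part of our form. The
result is a closed form $a_v$ with values in $TS$. The normal component of the
equation $Da_v=0$ says that $\tr a_v=0$.

The flat bundle $E|_{\dd C}$ is obtained from $E|_S$ by cutting along $\a$ and
regluing by the rotations through the bending angles. Along $\a_j$ the form
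$a_v$ is a multiple of $dt\otimes K$, which commutes with these rotations. So
the same regluing applies to the connection deformed by $a_v$, and it bends the
deformed surface by the same angles. In other words $a_v$, transferred face by
face to $\dd C$, represents $Bv$.

Write $dr(z)=Bv+iBw$, and let $\omega'$ be any smooth representative of $z$.
Then $a_v+ia_w-\omega'=Ds$ on $\dd C$, for a continuous section $s$ which is
smooth on each face. Near $\a_j$, this form is the restriction of a smooth
closed form on a solid tube. That form is exact, because the tube retracts to
its intersection with $\dd C$, and a suitable primitive extends $s$. By a
partition of unity, $s$ extends smoothly to $N$. Put $\omega_0=\omega'+Ds$. Its
restriction to each face is $a_v+ia_w$, which is tangential and trace-free.
This is equivalent to (i).

By Lemma~\ref{lem:id}(ii) and Stokes' theorem,
$$\int_Cq(\omega_0,\omega_0)=\int_S\langle a_w\wedge a_v\rangle .$$
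The right side depends only on the classes $v,w$. By Goldman's
theorem~\cite{Go}, on each component of $S$ it is a constant multiple of
$\varpi(v,w)$. To find the constant, take $w=e_{\a_j}$. Near $\a_j$ the core is
a wedge $0\le\phi\le\pi-\theta_j$. The increase $iBw$ of $\theta_j$ is
represented by $i\,d\chi\otimes K$ on the face $\phi=\pi-\theta_j$, where
$\chi(r)$ rises from $0$ to $1$. This face has outward normal $e_\phi$, so it is
oriented by $(e_t,e_r)$. The integral is therefore
$$d\log l_{\a_j}(v)\int d\chi\wedge dt=-dl_{\a_j}(v)=\varpi(v,w).$$
So the constant is $1$, and (ii) follows from (\ref{eq:h}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Lemma~\ref{lem:lsc}, we need only show that $h(z)\ge\|z\|^2$.

\medskip\noindent{\bf Case 1:} {\it $\s$ is polyhedral without cusps.}
Take $\omega_0$ from Lemma~\ref{lem:adapted}. Let $\Omega_k$ be compact domains
with smooth convex boundary which decrease to $C$, for instance those bounded
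by Labourie's constant curvature surfaces~\cite{La}. Limits of their outward
normals are normals of support planes of $C$. Since the interior dihedral
angles of $C$ are positive, there is a fixed smooth vector field $Y$ with
$\langle Y,n\rangle\ge1$ on $\dd\Omega_k$ for all large $k$. Applying the
divergence theorem to $|s|^2Y$ gives
\begin{equation}\label{eq:trace}
\|s\|_{L^2(\dd\Omega_k)}\le c\,\|s\|_{H^1(\Omega_k)},
\end{equation}
with $c$ independent of $k$. Applying it to a cutoff function times $Y$ shows
that the part of $\dd\Omega_k$ within distance $\epsilon$ of $\a$ has area
$O(\epsilon)$, uniformly in $k$.

Consider the covector $b_k(u)=\langle\omega_0u-(\tr\omega_0)u,n\rangle$ on
$\dd\Omega_k$. It is uniformly bounded. By Lemma~\ref{lem:adapted}(i), it tends
to zero uniformly outside any neighborhood of $\a$. Hence
$\|b_k\|_{L^2(\dd\Omega_k)}\to0$.

Let $s_k$ be given by Proposition~\ref{prop:gauge} on $\Omega_k$. Put
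$\omega_k=\omega_0+Ds_k$ and $x_k=\|\omega_k\|_{L^2(\Omega_k)}$. The $L^2$
norms of the $s_k$ are bounded, so $\|s_k\|_{H^1}=O(1+x_k)$. By
Lemma~\ref{lem:id}, Lemma~\ref{lem:adapted}(ii) and (\ref{eq:trace}),
\begin{align*}
x_k^2&=\int_{\Omega_k}q(\omega_0,\omega_0)
+2\Re\int_{\dd\Omega_k}b_k(\bar s_k)+\int_{\Omega_k}q(Ds_k,Ds_k)\\
&\le h(z)+o(1)\,(1+x_k).
\end{align*}
Thus $\limsup x_k^2\le h(z)$. Since $\omega_k$ represents $z$ on $C$, we have
$\|z\|\le x_k$, and the inequality follows.

\medskip\noindent{\bf Case 2:} {\it $\s$ is polyhedral with cusps.}
Take $\s^\epsilon$ from Lemma~\ref{lem:approx}. Let $z^\epsilon$ be the tangent
vector at $\s^\epsilon$ with the same components as $z$ in the coordinates of
Section~\ref{sec:poly}. It annihilates the trace of each $\a_j\subset P$. As
$\a_j$ is loxodromic in $\s^\epsilon$, this means that $dL_j(z^\epsilon)=0$.
Hence the curves of $P$ contribute nothing to (\ref{eq:hFN}) at $\s^\epsilon$.
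The other terms converge, so $h(z^\epsilon)\to h(z)$. Now apply Case 1 and
Lemma~\ref{lem:lsc}.

\medskip\noindent{\bf Case 3:} {\it $\s$ is arbitrary.}
Polyhedral structures are dense in $\Q_P-\F$ and $h$ is continuous, so
Lemma~\ref{lem:lsc} applies once more.
\end{proof}

\section{Local parameterization}\label{sec:local}

\begin{cor}\label{cor:dm}
The map $m:\Q_P-\F\to\T_P$ is a local $C^1$ diffeomorphism.
\end{cor}

\begin{proof}
If $dm(z)=0$, then $h(z)=0$ and so $z=0$. The dimensions agree.
\end{proof}

Fix a stratum of $\P(N,\lambda)$ with parabolic locus $P$, and let $\A_P$ be
the set of values taken on it by $\theta=(\theta_j)$. By
Theorem~\ref{thm:bend}, $\A_P$ is convex and each $\theta\in\A_P$ comes from
one structure $\s(\theta)$. By Lemma~\ref{lem:approx}(i), $\A_P$ is relatively
open in the orthant $\{\theta_j\ge0\}$ and $\s(\theta)$ is continuous.

\begin{prop}\label{prop:jac}
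The map $\theta\mapsto\s(\theta)$ is a real-analytic immersion of $\A_P$ in
$\Q_P$. The lengths $l_{\mu_j}$ are real-analytic in $\theta$, and
$\dd V/\dd\theta_j=\frac12l_{\mu_j}$. The matrix $(\dd l_{\mu_j}/\dd\theta_k)$
is symmetric and negative definite.
\end{prop}

\begin{proof}
Consider the equation $r(\s)=\hol(m,\sum\theta_j\mu_j)$ in the unknowns
$(\s,m)\in\Q_P\times\T_P$. At a point of the stratum, its linearization is
$(z,v)\mapsto dr(z)-Bv$. If this vanishes, then $h(z)=0$ by (\ref{eq:h}), so
$z=0$ and $v=0$. Both sides have real dimension $4d$. The implicit function
theorem thus gives a unique local solution, real-analytic in $\theta$. By
continuity it equals $(\s(\theta),m(\s(\theta)))$ for $\theta\in\A_P$.

Differentiating in a direction $\dot\theta\ne0$ gives $dr(z)=Bv+iBw$, where
$z=\dot\s$, $v=\dot m$ and $w=\sum\dot\theta_je_{\mu_j}$. Applying
(\ref{eq:inj}) to the positive and negative parts of $\dot\theta$ shows that
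$w\ne0$. Hence $z\ne0$, and
$$\sum_j\dot\theta_j\,\dot l_{\mu_j}=\varpi(w,v)=-h(z)\le-\|z\|^2<0 .$$
The formula for $\dd V/\dd\theta_j$ is Theorem~\ref{thm:bon}(iii), and it
implies the symmetry.
\end{proof}

We also obtain holomorphic coordinates at every convex structure $\s$. By
Theorem~\ref{thm:bon}(i), a real-analytic function $f$ near $m(\s)$ determines
a holomorphic function $\hat f$ near $r(\s)$ by the rule
$\hat f(\hol(m,\b(\s)-\pi P))=f(m)$.

\begin{cor}
Suppose that the common kernel of $df_1,\dots,df_d$ at $m(\s)$ is Lagrangian
for $\varpi$. Then the $\hat f_j\circ r$ are holomorphic coordinates on $\Q_P$
near $\s$.
\end{cor}

\begin{proof}
If $d\hat f_j(Bv+iBw)=df_j(v)+i\,df_j(w)$ vanishes for all $j$, then
$\varpi(v,w)=0$. Apply (\ref{eq:h}) and Theorem~\ref{thm:D}.
\end{proof}

When $\s$ is bent along a pants decomposition and the $f_j$ are the lengths of
its curves, these are the complex length coordinates of~\cite{CS}, restricted
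to $\Q_P$.

\section{The comparison theorem}\label{sec:comp}

\subsection{A constrained minimum}

By~\cite[Theorem 1.1]{DS2}, $m:\Q_\emptyset\to\T_\emptyset$ is a homeomorphism.
We may therefore regard $V^*$ and $\b$ as continuous functions on
$\T_\emptyset$. By (\ref{eq:dual}) and Corollary~\ref{cor:dm},
\begin{equation}\label{eq:dW}
dV^*=-\tfrac12\,dl_\b
\end{equation}
outside the closed set $m(\F)$. That set lies in countably many submanifolds of
codimension $d\ge3$, so in any chart almost every segment avoids it. By
continuity, the integrated form of (\ref{eq:dW}) holds on all segments. Hence
$V^*$ is $C^1$ and (\ref{eq:dW}) holds on all of $\T_\emptyset$.

\begin{prop}\label{prop:min}
Let $\s'$ be polyhedral without cusps, with bending lamination
$\b'=\sum\theta'_j\a_j$, and let $b>0$. Then $F=2V^*+l_{\b'}$ attains its
infimum on
$$\K=\{m\in\T_\emptyset:\ l_{\a_j}(m)\le b\text{ for all }j\}.$$
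\end{prop}

\begin{proof}
We use two consequences of the bound $b$. First, by the collar lemma, a
sufficiently short closed geodesic of a metric in $\K$ is a power of some
$\a_j$, and so is non-trivial in $N$. By Theorem~\ref{thm:BC}, the length of the
bending lamination is bounded on $\K$. In particular $F$ is bounded below.

Second, $\a$ is doubly incompressible~\cite[\S2.3]{CS}. Thurston's relative
boundedness theorem~\cite[Theorem 3.1]{Th1} says that the discrete faithful
representations in which such a system has bounded total length form a compact
set modulo conjugation. So each element of $\pi_1(N)$ has bounded translation
length in the structures $m^{-1}(\K)$.

For each $j$, choose a simple closed curve $\delta_j$ which meets $\a_j$ once
or twice and misses the other curves of $\a$. The function $\sum l_{\delta_j}$
is proper on $\K$. So for $\eta>0$, the function $F+\eta\sum l_{\delta_j}$ has
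a minimum at some $m_\eta\in\K$. Let $\b_\eta$ be the bending lamination there.
By (\ref{eq:dW}) and Lagrange multipliers, at $m_\eta$ we have
\begin{equation}\label{eq:lag}
dl_{\b_\eta}=\sum_jc_j\,dl_{\a_j}+\eta\sum_jdl_{\delta_j},
\end{equation}
where $c_j\ge\theta'_j$, with equality if $l_{\a_j}(m_\eta)<b$.
Lemma~\ref{lem:int} gives
\begin{equation}\label{eq:ints}
i(\b_\eta,\a_j)\le2\eta,\qquad
i(\b_\eta,\delta_j)\le c_j\,i(\a_j,\delta_j)+O(\eta).
\end{equation}

It suffices to show that each $l_{\delta_j}(m_\eta)$ is bounded as $\eta\to0$,
for then a subsequence of $m_\eta$ converges to a minimum of $F$. Suppose
instead that $l_{\delta_1}(m_\eta)\to\infty$ along a sequence. For a geodesic
arc $k$ in $m_\eta$, set
$$\kappa(k)=\int_k\sin\psi\,d\b_\eta,$$
where $\psi$ is the angle between $k$ and the leaves. Fix $\vartheta$ with
$\theta_1'<\vartheta<\pi$, and let $R=R(\vartheta)$ be as in
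Lemma~\ref{lem:qg}. We claim that for small $\eta$, every arc $k$ of length $R$
in $\delta_1$ has $\kappa(k)\le\vartheta$. By that lemma, the translation
length of $\delta_1$ then tends to infinity, which is a contradiction.

If the claim fails, choose arcs $k_\eta$ with $\kappa(k_\eta)>\vartheta$, and
let $x_\eta$ be their midpoints. After passing to a subsequence there are two
cases.

\medskip\noindent{\bf Case 1:} {\it the injectivity radius of $m_\eta$ at
$x_\eta$ tends to $0$.}
The geodesic $\delta_1$ misses the standard collars of the $\a_j$ with $j\ne1$.
So $l_{\a_1}(m_\eta)\to0$, and eventually $k_\eta$ lies in the standard collar
of $\a_1$. In particular $c_1=\theta_1'$. Now $\delta_1$ meets this collar in
$i(\a_1,\delta_1)$ arcs. If there are two, then each leaf segment of $\b_\eta$
in the collar either is $\a_1$, or crosses the collar and meets the two arcs
alternately. Their measures thus differ by at most $i(\b_\eta,\a_1)$. Whether
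there are one or two, (\ref{eq:ints}) shows that each has measure at most
$\theta'_1+O(\eta)$. This contradicts $\kappa(k_\eta)>\vartheta$.

\medskip\noindent{\bf Case 2:} {\it the injectivity radius at $x_\eta$ is
bounded below.}
We may assume that the surfaces based at $x_\eta$ converge geometrically to a
finite area surface. It is cut into pairs of pants by the limits of those
$\a_j$ which are not pinched. We may also assume that $k_\eta$ converges to an
arc $k_\infty$ and, as their lengths are bounded, that the measures $\b_\eta$
converge locally to a measured lamination $\b_\infty$ of finite length.

By (\ref{eq:ints}), $\b_\infty$ crosses no pants curve. The interior of a pair
of pants contains only finitely many simple complete geodesics, all of infinite
length. So $\b_\infty$ is supported on the pants curves.

The arc $k_\infty$ meets no $\a_j$ with $j\ne1$. If $\a_1$ is not pinched, then
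$l_{\delta_1}\to\infty$ forces the twist along $\a_1$ to diverge, so the angles
at which $\delta_1$ crosses $\a_1$ tend to zero. Thus each leaf of $\b_\infty$
either misses the closed arc $k_\infty$ or contains it. In the universal cover,
the integrand defining $\kappa(k_\eta)$ is therefore arbitrarily small near the
support of $\b_\infty$, while the remaining leaves which meet $k_\eta$ have
mass tending to zero. Hence $\kappa(k_\eta)\to0$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{prop}\label{prop:weak}
For any two convex structures $\s,\s'$,
\begin{equation}\label{eq:weak}
V(\s')\le V^*(\s)+\tfrac12\,l_{\b(\s')}(\s).
\end{equation}
\end{prop}

\begin{proof}
Put $\b'=\b(\s')$. Suppose first that neither structure has cusps and that
$\s'$ is polyhedral. Choose $b$ so that $m(\s)\in\K$, and let $\s_0$ be a
structure at which $F$ is minimal on $\K$. Equation (\ref{eq:lag}) holds there
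with $\eta=0$. By (\ref{eq:inj}), $\b(\s_0)=\sum c_j\a_j$ with all
$c_j\ge\theta'_j>0$.

We check that $\s_0$ is not Fuchsian. If it were, its core would be a surface
$\Sigma$ with boundary $\a$, whose interior is doubly covered by the union of
pants $\dd\bar N-\a$. A connected double cover has even Euler characteristic,
so $\Sigma$ would be a pair of pants and $\bar N=\Sigma\times I$. An arc joining
two boundary components of $\Sigma$ would give an essential disk meeting $\a$
twice. This contradicts conditions (a) and (c) for $\b'$.

So $\s_0$ and $\s'$ lie in the same stratum of $\P(N,\a)$. By
Proposition~\ref{prop:jac}, or by~\cite{CS}, $V$ is concave there, whence
$$V(\s')\le V(\s_0)+\tfrac12\sum_j(\theta'_j-c_j)\,l_{\a_j}(\s_0)
=\tfrac12F(m(\s_0))\le\tfrac12F(m(\s)).$$
This is (\ref{eq:weak}).

Now keep $\s$ without cusps, so that $\mu\mapsto l_\mu(\s)$ is continuous on
$\ML_\emptyset$. Lemma~\ref{lem:approx}(ii) extends (\ref{eq:weak}) to all
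polyhedral $\s'$, and Lemma~\ref{lem:approx}(i) then extends it to all $\s'$.

Finally, fix $\s'$ and let $\s\in\Q_P-\F$. If $\b'$ crosses $P$, the right side
is infinite. If not, Lemma~\ref{lem:approx}(ii) gives (\ref{eq:weak}) for
polyhedral $\s$. The right side is continuous on $\Q_P$, so
Lemma~\ref{lem:approx}(i) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that equality holds in (\ref{eq:weak}), and let $P=P(\s)$. Then
$l_{\b'}(\s)$ is finite, so $\b'$ does not cross $P$. By
Proposition~\ref{prop:weak}, $\s$ minimizes $2V^*+l_{\b'}$ on $\Q_P-\F$. So by
(\ref{eq:dual}),
$$(dl_{\b'}-dl_\b)\circ dm=0\quad\text{at }\s .$$
By Corollary~\ref{cor:dm} and (\ref{eq:inj}), $\b$ and $\b'$ agree on
$\dd\bar N-P$. Since weights are at most $\pi$, we have $\b'=\b-\nu$ for a
non-negative measure $\nu$ on $P$. As $l_\nu(\s)=0$, the assumed equality reads
$V(\s')=V(\s)$.

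Suppose that $\nu\ne0$. By Theorem~\ref{thm:bend} there are convex structures
$\s_t$ with bending laminations $\b-t\nu$ for $0\le t\le1$, and $\s_t\to\s$
strongly as $t\to0$. By~\cite{Ta}, $V(\s_t)\to V(\s)$. For $t>0$ the $\s_t$ lie
in a single stratum, in which the curves of $\nu$ are not parabolic.
Proposition~\ref{prop:jac} gives
$$\frac{d}{dt}V(\s_t)=-\tfrac12\,l_\nu(\s_t)<0 .$$
Hence $V(\s')<V(\s)$, a contradiction. So $\b'=\b$, and $\s'=\s$ by
Theorem~\ref{thm:bend}.

This proves (\ref{eq:main}). Exchanging $\s$ and $\s'$ and adding gives
(\ref{eq:mono}).
\end{proof}

\section{Global parameterization}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Write $l=(l_{\mu_j})$ and $\theta=(\theta_j)$. For distinct
$\s,\s'\in\P(N,\lambda)$ all these lengths are finite, and (\ref{eq:mono})
becomes
\begin{equation}\label{eq:dot}
\big(l(\s)-l(\s')\big)\cdot\big(\theta(\s)-\theta(\s')\big)<0 .
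\end{equation}
If $\s$ and $\s'$ had the same image under the map $\Phi$ of the theorem, every
term of this scalar product would vanish. So $\Phi$ is injective.

Now restrict to a stratum, and regard $l$ and $\Phi$ as functions on $\A_P$.
The Jacobian determinant of $\Phi$ is a principal minor of the definite matrix
in Proposition~\ref{prop:jac}. Thus $\Phi$ is a real-analytic local
diffeomorphism.

It remains to show that its inverse is continuous, including along the faces
$\theta_j=0$. Suppose that $\Phi(\theta^k)\to\Phi(\theta)$. Let $y^k$ agree
with $\theta$ in the coordinates $j\le p$ and with $\theta^k$ in the others, so
that $y^k\to\theta$. If $\theta^k\not\to\theta$, then along a subsequence
$|\theta^k-y^k|\ge\epsilon>0$. We may take $\epsilon$ so small that the closed
$2\epsilon$-ball about $\theta$ in the orthant lies in $\A_P$. We may also
assume that the unit vectors $u^k$ in the direction $\theta^k-y^k$ converge to
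some $u$. By (\ref{eq:dot}),
$$\big(l(\theta^k)-l(y^k)\big)\cdot u^k
\le\big(l(y^k+\epsilon u^k)-l(y^k)\big)\cdot u^k
\longrightarrow\big(l(\theta+\epsilon u)-l(\theta)\big)\cdot u<0 .$$
But the left side tends to $0$, since $u^k$ involves only the coordinates
$j\le p$. Hence $\theta^k\to\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that two convex structures in $\Q_P$ share either the metric or the
bending measure on each component of $\dd\bar N-P$. Then each component
contributes equally to the two sides of (\ref{eq:mono}), so the structures
coincide. In particular $m$ is injective on $\Q_P-\F$. By
Corollary~\ref{cor:dm}, it maps this set diffeomorphically onto an open set.

It remains to include the Fuchsian structures, and we may assume that $d>0$.
Since $m|_\F$ is finite-to-one, all fibers of $m$ are finite. Given
$\s\in\Q_P$, take a small closed ball $U$ around $\s$ with
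$m(\s)\notin m(\dd U)$. Recall that $\F$ is nowhere dense and that $m(\F)$ has
measure zero. So there are points $\s_1\notin\F$ arbitrarily near $\s$ with
$m(\s_1)\notin m(\F)$. Such a value has exactly one preimage, at which $dm$ is
invertible. Thus $m|_U$ has degree $\pm1$ over a neighborhood of $m(\s)$, and
$m(U)$ contains that neighborhood. This shows that $m$ is open.

If $m$ identified two points, an open set of values would therefore have at
least two preimages. Some of these values lie outside $m(\F)$, which is
impossible. So $m$ is injective and open. It is also proper, and $\T_P$ is
connected, so $m$ is a homeomorphism.
\end{proof}

We end with two restatements of (\ref{eq:main}). The first extends the
concavity theorem of~\cite{CS} to all laminations.

\begin{cor}
(i) For every $\lambda$, the volume $V$ is a strictly concave function of
$(\theta_1,\dots,\theta_n)$ on $\P(N,\lambda)$.

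(ii) If $\b'$ satisfies (a)--(c), then the convex structure bent along $\b'$ is
the unique minimum of $V^*+\frac12l_{\b'}$ among all convex structures on $N$.
The minimum value is the volume of its convex core.
\end{cor}

\begin{proof}
For (i), the domain is convex by Theorem~\ref{thm:bend}. At each point,
(\ref{eq:main}) provides an affine function which agrees with $V$ there and
exceeds it elsewhere. Part (ii) is immediate.
\end{proof}

\section*{Appendix}

We prove the two lemmas used in Proposition~\ref{prop:min}. In both, $S$ is a
closed hyperbolic surface.

\begin{applemma}\label{lem:int}
Let $\b,\nu_1,\dots,\nu_k$ be measured laminations, possibly crossing one
another, such that $dl_\b=\sum dl_{\nu_j}$ at the point $S$ of Teichm\"uller
space. Then $i(\b,\gamma)\le\sum i(\nu_j,\gamma)$ for every simple closed curve
$\gamma$.
\end{applemma}

\begin{proof}
Use the shear coordinates of a maximal lamination containing the support of
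$\b$. They identify Teichm\"uller space with a convex open set on which $l_\b$
is linear~\cite[Theorems A and E]{Bo1}. The length of every measured lamination
is convex in these coordinates. This is due to Th\'eret~\cite{The},
extending~\cite{BBFS}; see also~\cite[Proposition 6.3]{MV}. So
$\sum l_{\nu_j}-l_\b$ is convex and has a critical point, and hence is bounded
below. Evaluate it on the image of $S$ under the $n$th power of the Dehn twist
about $\gamma$, divide by $n\,l_\gamma(S)$, and let $n\to\infty$. The limit is
$\sum i(\nu_j,\gamma)-i(\b,\gamma)$.
\end{proof}

\begin{applemma}\label{lem:qg}
For each $0<\vartheta<\pi$ there are $R,c>0$ with the following property. Let
$\b$ be a measured lamination and $\delta$ a closed geodesic on $S$. Suppose
that $\int_k\sin\psi\,d\b\le\vartheta$ for every arc $k$ of length $R$ in a
lift of $\delta$. Then $\delta$ has translation length at least
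$c\,l_\delta(S)$ in $\hol(S,\b)$.
\end{applemma}

\begin{proof}
We show that if $k$ has length $|k|\le R$, then the endpoints of its bent image
are at least $|k|\cos(\vartheta/2)$ apart. Bending along $\b$ is a limit of
bendings along finitely many of its leaves~\cite{EM}, so we may assume that the
image is a polygonal path. A rotation through $a$ about a leaf which meets $k$
at angle $\psi$ moves the unit tangent along a spherical arc of length
$a\sin\psi$. The total turning of the path is thus at most $\vartheta$.

Choose a point $x$ of the path and a unit vector $u$ at $x$ so that the
turning on either side, measured from $u$, is at most $\vartheta/2$. Let $f$ be
the signed distance from the plane through $x$ normal to $u$. Since $f$ is
convex where it is non-negative, the angle between the forward path and
$\nabla f$ does not increase along geodesic pieces. At a corner it increases by
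at most the turning angle. So $f'\ge\cos(\vartheta/2)$ along the forward path,
and by symmetry along the backward path. As $f$ is $1$-Lipschitz, the assertion
follows.

For $R$ large in terms of $\vartheta$, the local-to-global principle for
quasigeodesics~\cite[Chapter 3]{CDP} now shows that the bent image of a lift of
$\delta$ is a quasigeodesic, with constants depending only on $\vartheta$. The
holonomy of $\delta$ shifts its parameter by $l_\delta(S)$, which gives the
lemma.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{BBFS} M.~Bestvina, K.~Bromberg, K.~Fujiwara and J.~Souto, Shearing
coordinates and convexity of length functions on Teichm\"uller space,
{\it Amer. J. Math.} 135 (2013).

\bibitem{Bo1} F.~Bonahon, Shearing hyperbolic surfaces, bending pleated
surfaces and Thurston's symplectic form, {\it Ann. Fac. Sci. Toulouse Math.} 5
(1996).

\bibitem{Bo2} F.~Bonahon, Variations of the boundary geometry of 3-dimensional
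hyperbolic convex cores, {\it J. Differential Geom.} 50 (1998).

\bibitem{Bo3} F.~Bonahon, A Schl\"afli-type formula for convex cores of
hyperbolic 3-manifolds, {\it J. Differential Geom.} 50 (1998).

\bibitem{BO} F.~Bonahon and J.-P.~Otal, Laminations mesur\'ees de plissage des
vari\'et\'es hyperboliques de dimension 3, {\it Ann. of Math.} 160 (2004).

\bibitem{BC} M.~Bridgeman and R.~Canary, Bounding the bending of a hyperbolic
3-manifold, {\it Pacific J. Math.} 218 (2005).

\bibitem{CS} Y.-E.~Choi and C.~Series, Lengths are coordinates for convex
structures, {\it J. Differential Geom.} 73 (2006); arXiv:math/0406257.

\bibitem{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos,
{\it G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441,
Springer, 1990.

\bibitem{D} B.~Dular, Bending parameterization of geometrically finite
hyperbolic manifolds, arXiv:2609.29450.

\bibitem{DS1} B.~Dular and J.-M.~Schlenker, Convex co-compact hyperbolic
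manifolds are determined by their pleating lamination, arXiv:2403.10090.

\bibitem{DS2} B.~Dular and J.-M.~Schlenker, Convex co-compact hyperbolic
manifolds are determined by the induced metric on the boundary of their convex
core, arXiv:2612.00396.

\bibitem{EM} D.~B.~A.~Epstein and A.~Marden, Convex hulls in hyperbolic space,
a theorem of Sullivan, and measured pleated surfaces, in LMS Lecture Note
Series 111, 1987.

\bibitem{Go} W.~Goldman, The symplectic nature of fundamental groups of
surfaces, {\it Adv. Math.} 54 (1984).

\bibitem{HKT} R.~Hiptmair, P.~R.~Kotiuga and S.~Tordeux, Self-adjoint curl
operators, {\it Ann. Mat. Pura Appl.} 191 (2012).

\bibitem{HK} C.~Hodgson and S.~Kerckhoff, Rigidity of hyperbolic cone-manifolds
and hyperbolic Dehn surgery, {\it J. Differential Geom.} 48 (1998).

\bibitem{KT} Y.~Kamishima and S.~P.~Tan, Deformation spaces on geometric
structures, in {\it Aspects of low-dimensional manifolds}, Adv. Stud. Pure
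Math. 20, 1992.

\bibitem{KeS} L.~Keen and C.~Series, Pleating invariants for punctured torus
groups, {\it Topology} 43 (2004).

\bibitem{Ke} S.~Kerckhoff, Earthquakes are analytic, {\it Comment. Math. Helv.}
60 (1985).

\bibitem{KrS} K.~Krasnov and J.-M.~Schlenker, A symplectic map between
hyperbolic and complex Teichm\"uller theory, {\it Duke Math. J.} 150 (2009).

\bibitem{La} F.~Labourie, Probl\`eme de Minkowski et surfaces \`a courbure
constante dans les vari\'et\'es hyperboliques, {\it Bull. Soc. Math. France}
119 (1991).

\bibitem{Le} C.~Lecuire, Plissage des vari\'et\'es hyperboliques de dimension
3, {\it Invent. Math.} 164 (2006).

\bibitem{Ma1} F.~Mazzoli, The dual Bonahon--Schl\"afli formula,
arXiv:1808.08936.

\bibitem{Ma2} F.~Mazzoli, The infimum of the dual volume of convex co-compact
hyperbolic 3-manifolds, arXiv:2101.09380.

\bibitem{MV} F.~Mazzoli and G.~Viaggi, Length functions in Teichm\"uller and
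anti de Sitter geometry, arXiv:2212.11106.

\bibitem{Me} A.~Mesbah, The induced metric and bending lamination on the
boundary of convex hyperbolic 3-manifolds, arXiv preprint.

\bibitem{Sch} G.~Schwarz, {\it Hodge decomposition: a method for solving
boundary value problems}, Lecture Notes in Math. 1607, Springer, 1995.

\bibitem{Se} C.~Series, Thurston's bending measure conjecture for once
punctured torus groups, arXiv:math/0406056.

\bibitem{Ta} E.~Taylor, Geometric finiteness and the convergence of Kleinian
groups, {\it Comm. Anal. Geom.} 5 (1997).

\bibitem{The} G.~Th\'eret, Convexity of length functions and Thurston's shear
coordinates, arXiv:1408.5771.

\bibitem{Th1} W.~Thurston, Hyperbolic structures on 3-manifolds, III,
arXiv:math/9801058.

\bibitem{Th2} W.~Thurston, Minimal stretch maps between hyperbolic surfaces,
arXiv:math/9801039.

\bibitem{Wo} S.~Wolpert, On the Weil--Petersson geometry of the moduli space of
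curves, {\it Amer. J. Math.} 107 (1985).

\end{thebibliography}}

\end{document}
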